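\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\m}{\mathfrak m}
\newcommand{\K}{\mathcal K}
\renewcommand{\O}{\mathcal O}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{The roots of unity factor in class group moments at the prime $3$}
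\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sawin and Wood conjectured that roots of unity in a number field change the moments of the class groups of its extensions by an explicit factor. We prove their prediction for the $(\Z/3)^2$-moment of quadratic extensions of every number field containing the cube roots of unity, where this factor is $3$. We also prove it in twist families of cyclic quartic and quaternion extensions. These are cases of one theorem on quadratic twists of symplectic Galois modules of order $9$. The same theorem shows that, for an elliptic curve with no $3$-isogeny over any number field, the $3$-Selmer groups of its quadratic twists have average size $4$. The proof turns the count into an average along a unipotent orbit in the exceptional group $G_2$.
\end{abstract}

\maketitle

\section{Introduction}

Cohen and Lenstra \cite{CL} and Cohen and Martinet \cite{CM} predicted the distribution of the $p$-part of the relative class group $\Cl_{K|k}$, as $K$ runs over the extensions of a number field $k$ with a fixed Galois group $\Gamma$ of order prime to $p$. Malle's computations \cite{Mal08,Mal10} indicated that the prediction fails when $k$ contains the $p$th roots of unity. Sawin and Wood \cite[Conjecture 1.1]{SW} proposed a replacement. Suppose that $k$ has $u$ infinite places and exactly $p^r>1$ roots of unity of $p$-power order. They predict that the average number of surjections from $\Cl_{K|k}$ to a finite $\Z_p[\Gamma]$-module $A$ with $A^\Gamma=0$ is
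\begin{equation}\label{E:SW}
\frac{|(\wedge^2A)^\Gamma[p^r]|}{|A|^u}.
\end{equation}
The Cohen--Martinet value is $|A|^{-u}$, so the numerator is the entire effect of the roots of unity. For odd $p$, the smallest case in which the numerator is not $1$ is $\Gamma=C_2$ and $A=(\Z/3)^2$. We prove this case over every base field.

\begin{theorem}\label{T:quad}
Let $k$ be a number field with $u$ infinite places. Order the quadratic extensions $K/k$ that are split at all infinite places by the norm of their discriminant. Then the average of $|\Sur(\Cl_{K|k},(\Z/3)^2)|$ is
$$|\mu_3(k)|/9^{u}.$$
\end{theorem}

So for every $k$ containing $\mu_3$, the value \eqref{E:SW} is correct and the Cohen--Martinet value is not. In \cite{SW}, self-dual representations are divided into three types, with $\epsilon=1,0,-1$. Theorem~\ref{T:quad} concerns $\epsilon=1$. The next theorem gives a case of each of the other two.

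\begin{theorem}\label{T:Q8}
Suppose that $k$ contains $\mu_3$. Let $\Gamma\subset\SL_2(\F_3)$ be cyclic of order $4$ or quaternion of order $8$, let $A=\F_3^2$, and fix a surjection $\rho:\operatorname{Gal}(\bar k/k)\to\Gamma$. Let $K$ run over the $\Gamma$-extensions given by the twists $\rho\chi$ by quadratic characters, ordered by discriminant. Then the average of $|\Sur_\Gamma(\Cl_{K|k},A)|$ is $3/9^u$, as in \eqref{E:SW}.
\end{theorem}

The same factor $3$ governs elliptic curves.

\begin{theorem}\label{T:sel}
Let $E$ be an elliptic curve over a number field $k$, with no $3$-isogeny over $k$. When quadratic characters $\chi$ are ordered by conductor, the average size of $\operatorname{Sel}_3(E_\chi)$ is $4$.
\end{theorem}

All three results come from one theorem. Let $M$ be a Galois module over $k$ isomorphic as a group to $\F_3^2$, with an isomorphism $\wedge^2M\cong\mu_3$. Write $M_\chi=M\otimes\chi$. Call a class $z\in H^1(-,M_\chi)$ \emph{isotropic} if $z\cup z=0$ in $H^2(-,\mu_3)$. Call $z\in H^1(k,M_\chi)$ \emph{nondegenerate} if it does not come from a proper submodule of $M_\chi$. Let $S$ be a finite set of places containing those above $2$, $3$, $\infty$ and those where $M$ ramifies. Let $\mathfrak f(\chi)$ be the norm of the product of the primes outside $S$ at which $\chi$ ramifies.

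\begin{theorem}\label{T:main}
For each $v\in S$, fix a character $\chi_v$ of order at most $2$ and a set $\mathcal L_v\subset H^1(k_v,M_{\chi_v})$ of isotropic classes. Order the quadratic characters $\chi$ with these local components by $\mathfrak f(\chi)$. Then the average number of nondegenerate classes in $H^1(k,M_\chi)$ that are unramified outside $S$ and lie in $\mathcal L_v$ for all $v\in S$ is
$$3\prod_{v\in S}\frac{|\mathcal L_v|}{|H^0(k_v,M_{\chi_v})|}.$$
\end{theorem}

\subsection{The group $G_2$ and interpretation}
The classes in Theorem~\ref{T:main} are orbits of $\PGL_3$ on a $9$-dimensional variety $Y$. The factor $3$ is the Tamagawa number of $\PGL_3$, as in the work of Bhargava and Shankar \cite{BS}. Unlike their space of ternary cubic forms, $Y$ is not a vector space, and the geometry of numbers does not count its integral points.

Our main observation is that the quotient of $Y$ by a $2$-dimensional unipotent group is birational to a double quotient $N^-\backslash G_2/H$, where $N^-$ and $H$ are unipotent. The two sides have the same volume form, and the same integral structure outside codimension two. Counting points of $Y$ then amounts to averaging a function on $G_2(k)\backslash G_2(\A)$ along an expanding orbit of $H$, and Ratner's theorem applies. The rest of the proof controls the cusp and the codimension two discrepancies.

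\subsection{Previous work}
The $\Z/3$-moment for quadratic extensions was found by Davenport and Heilbronn \cite{DH} over $\Q$, and by Datskovsky and Wright \cite{DW} over every number field. It does not detect roots of unity, because $\wedge^2(\Z/3)=0$. Ellenberg's survey \cite{Ell} records that no other moment of the $3$-part was known even for imaginary quadratic fields. Pagano \cite{Pag} has since announced that the average of $|\Cl_K[3]|^2$ over imaginary quadratic fields is bounded. We do not use that result.

For $\Gamma=C_2$ and $r=1$, the value \eqref{E:SW} agrees with Malle's conjecture \cite{Mal10}. Over $\F_q(t)$, it is proved in \cite{SW} as $q\to\infty$, and for $q$ large in terms of $\Gamma$ and $A$ by Landesman and Levy \cite{LL}; see also \cite{SW2}. We know of no earlier proof over a number field of a case of \eqref{E:SW} with $p$ odd and numerator greater than $1$.

The value $4$ in Theorem~\ref{T:sel} is that of the Poonen--Rains model \cite{PR}. Bhargava and Shankar \cite{BS} proved it for the family of all elliptic curves over $\Q$. For quadratic twists, the closest results we know are the averages of $3$-isogeny Selmer groups in \cite{BKLS} and Smith's work on $2$-power Selmer groups \cite{Smi}.

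The description of the Heisenberg parabolic of $G_2$ by binary cubic forms is standard \cite{JR,GGS}. Counting points by equidistributing translated orbits is the method of \cite{EMS} and its predecessors. We believe that the birational map above is new.

\subsection{Further remarks}
\begin{remark}
We prove particular moments, without an error term. The full conjecture of \cite{SW} remains open.
\end{remark}

\begin{remark}
The conjecture of \cite{SW} does not fix an ordering of the $\Gamma$-extensions. The families in Theorem~\ref{T:Q8} partition these extensions, and we prove \eqref{E:SW} in each family. We do not prove the uniformity needed to order their union by the product of the ramified primes.
\end{remark}

\subsection{Outline of the paper}
Section~\ref{S:ex} gives an example. Section~\ref{S:orb} parametrizes cohomology classes by orbits on $Y$, and Section~\ref{S:G2} relates $Y$ to $G_2$. Section~\ref{S:loc} compares the two sides over local fields. Section~\ref{S:dyn} contains the equidistribution results, which we use in Section~\ref{S:up} to bound the cusp and the tail of a sieve. We prove Theorem~\ref{T:main} in Section~\ref{S:main} and deduce the other theorems in Section~\ref{S:app}.

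\subsection{Notation}
We write $\A$ for the adeles of $k$, $k_S=\prod_{v\in S}k_v$, and $[G]=G(k)\backslash G(\A)$. At a finite place $v$, we write $q$ for the size of the residue field and $\varpi$ for a uniformizer. Local measures come from gauge forms and self-dual measures on $k_v$, so adelic measures are Tamagawa measures. We embed $\R_{>0}$ diagonally in $k_\infty^\times$ so that $t$ has idele norm $t$. We write $M_D$ for the twist of $M$ by the character of $k(\sqrt D)$.

Theorem~\ref{T:main} for a larger set $S$ implies it for a smaller one, by summing over the characters and unramified classes at the added places. So we assume that $\O_S$ is a principal ideal domain. We also assume that all the varieties, maps and identities constructed below over $k$ extend over $\O_S$.

\section{Example: $k=\Q(\sqrt{-3})$}\label{S:ex}

In this section, we spell out Theorem~\ref{T:quad} for one of the fields studied by Malle. Let $h=|\Cl_{K|k}[3]|$, so that there are $(h-1)(h-3)$ surjections to $(\Z/3)^2$. Here $u=1$, and the average of $h$ is $4/3$ by \cite{DW}. Theorem~\ref{T:quad} gives average $1/3$ for $(h-1)(h-3)$. So the average of $h^2$ is $8/3$, whereas Cohen and Martinet predict $22/9$.

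The Cauchy--Schwarz inequality applied to $h-1$ shows that $3$ divides the relative class number for at least $1/9$ of these extensions. For general $k$, the same argument gives lower density at least $1/(|\mu_3(k)|+2\cdot3^u)$.

\section{Cohomology classes as orbits}\label{S:orb}

In this section, we construct $Y$ and describe its orbits and local volumes.

We have $M\cong E[3]$ for some elliptic curve $E/k$. Indeed, $\SL_2(\F_3)$ acts on $X(3)\cong\mathbb P^1$ through a linear representation, so the twist of $X(3)$ by $M$ is $\mathbb P^1$ by Hilbert 90. Take a short Weierstrass model of $E$ in $\mathbb P(V)$, where $V=k^3$. Let $\Theta\subset\SL(V)$ be the preimage of $E[3]\subset\PGL(V)$. Let $\iota$ be the reflection inducing $-1$ on $E$, and put $W=\Theta\rtimes\langle\iota\rangle$ and $\m=V^\iota$.

Over $\bar k$ there are \emph{Hesse coordinates} $(P_1,P_2,P_3)$ on $V$. In them, $W$ is generated by the permutation matrices and the diagonal matrices of cube roots of unity with determinant $1$, and $\iota$ exchanges $P_2$ and $P_3$. The nine reflections of $W$ fix nine planes, the \emph{mirrors}. Mirrors meet in twelve lines, the \emph{vertices}. Each vertex lies on three mirrors, and the vertices form four $W$-orbits. The mirror $\m$ contains one vertex from each orbit, and any of these four is spanned by $(1,0,0)$ in suitable Hesse coordinates.

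Let $Y=W\backslash\GL_3$. A point of $Y$ over a field $K$ is represented by a matrix $F$ with $\sigma F=w_\sigma F$ for a cocycle $w_\sigma\in W$. Its columns $P,b_1,b_2$ are a basis of the corresponding twisted form $V_F$ of $V$. Put $D(F)=\det(F)^2$. Since $\mu_3\subset W$, the group $G''=\mathbb G_m\times G'$, where $G'=\PGL_3$, acts on $Y$ by
$$t\cdot F=t^{1/3}F,\qquad F\cdot g=\det(g)^{-1/3}Fg.$$
The function $D$ is $G'$-invariant, and $D(t\cdot F)=t^2D(F)$. Diagonal matrices acting on the left are written in a basis of $V$ in which $\iota=\diag(1,1,-1)$.

\begin{lemma}\label{L:orb}
Let $K$ be $k$ or $k_v$, and let $D\in K^\times$. The $G'(K)$-orbits on the fiber $Y_D(K)$ correspond to the isotropic classes $z\in H^1(K,M_D)$, and have stabilizer $H^0(K,M_D)$. If $K=k$ and $z$ is nondegenerate, then $P$ lies on no mirror for any $F$ in the orbit.
\end{lemma}

\begin{proof}
The fiber $Y_D$ is homogeneous under $G'$, and the point $\diag(1,1,\sqrt D)$ has stabilizer $M_D$. So the orbits are the kernel of $H^1(K,M_D)\to H^1(K,\PGL_3)\subset\operatorname{Br}(K)[3]$. This map is quadratic with the cup product as its bilinear form \cite{ON}, and it is even because of $\iota$. Hence it equals $\pm\frac12z\cup z$.

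With the twisted Galois action, the nine mirrors form the torsor $z$. The mirrors through $P$ form a Galois-stable subset, which if nonempty is a point or an affine line. Then $z$ comes from a proper submodule.
\end{proof}

The gauge form $dF/\det F$ descends to $Y$. It equals $dD\wedge dg$ for an invariant form $dg$ on $G'$. For $F_z$ in the orbit $(D,z)$, put $O_\phi(D,z)=\int_{G'(k_v)}\phi(F_z\cdot g)\,dg$. Then
\begin{equation}\label{E:int}
\int_{Y(k_v)}\phi=\int_{k_v^\times}\sum_z\frac{O_\phi(D,z)}{|H^0(k_v,M_D)|}\,dD.
\end{equation}

For $v\notin S$, call $F\in Y(k_v)$ \emph{minimal} if its entries are integral and $v(D)\le1$. Suppose that $F$ is integral and that a generator of tame inertia acts on $V_F$ with eigenvalues $\exp(2\pi ie_j)$, where $0\le e_j<1$. Then $v(D)\ge2\sum e_j$. We have $\sum e_j\ge1$ unless this generator is trivial or a reflection. So a minimal $F$ is a basis of the lattice of all integral vectors in $V_F$. Over an unramified extension it has the form
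\begin{equation}\label{E:D1}
F=\diag(1,1,\sqrt{D_1})\,F',
\end{equation}
with $F'$ unimodular and $v(D_1)\le1$.

Two minimal points in one $G'(k_v)$-orbit therefore differ by $G'(\O_v)$. By Lang's theorem, the orbits that contain a minimal point are those with $v(D)\in\{0,1\}$ and $z$ unramified. (When $v(D)=1$, we have $H^i(k_v,M_D)=0$ for all $i$.) Let $1_{\min}$ be the indicator function of the minimal points. Its orbital integral on these orbits is $\vol G'(\O_v)$, and by \eqref{E:int} its integral is $(1-q^{-2})\vol G'(\O_v)$.

\section{From orbits to $G_2$}\label{S:G2}

In this section, we construct the birational map and study it in codimension one.

\subsection{Frames}
In Hesse coordinates, the invariants of $W$ are generated by
$$y_1=\tfrac12(P_1^3+P_2^3+P_3^3),\qquad y_2=P_1P_2P_3,\qquad x=2y_1^2-2\sum_{i<j}P_i^3P_j^3.$$
Write $y=(y_1,y_2)$. Put $J=\prod_{i<j}(P_i^3-P_j^3)$. Then $J^2=\Delta(y,x)$, where $\Delta$ is a cubic in $x$ with constant leading coefficient. We also use the coordinates $(r,s,\delta)$ given by $P=(r,s+\delta,s-\delta)$, and put $P_0=(r,s)\in\m$. The vertices in $\m$ are given by $s(r^3-s^3)=0$.

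Modulo multiples of $P$, the $W$-equivariant quartic maps $V\to V$ are
$$\xi_\lambda(P)=\lambda_1(P_2^2P_3^2,\,P_1^2P_3^2,\,P_1^2P_2^2)+\lambda_2(P_1^4,P_2^4,P_3^4),\qquad\lambda=(\lambda_1,\lambda_2)\in\m.$$
We have $\det(P,\xi_{(1,0)}(P),\xi_{(0,1)}(P))=\pm J$. Put $R(P_0)=s^4+r^3s$. In the coordinates $(r,s,\delta)$, direct expansion gives
\begin{align}
\xi_{P_0}(P)-R(P_0)P&=\big(r\delta^2(\delta^2-2s^2),\ \delta^2(r^3+6s^3+s\delta^2),\ s\delta(3s^3-3r^3+4s\delta^2)\big),\label{E:ker}\\
\xi_{(0,1)}(P)-r^3P&=\big(0,\ -r^3s+s^4+6s^2\delta^2+\delta^4,\ \delta(-r^3+4s^3+4s\delta^2)\big).\label{E:vert}
\end{align}
In particular $\xi_\lambda(\lambda)=R(\lambda)\lambda$. The condition that $\xi_\lambda(\lambda)$ be parallel to $\lambda$ determines $\lambda\mapsto\xi_\lambda$ up to a scalar and multiples of $P$. So we may choose this map over $k$, adjusting $R$ accordingly.

Fix a $k$-basis of $\m$. The \emph{frame} of $F=(P,b_1,b_2)$ is $w(F)=(\xi,y(P),x(P))$, where $\xi$ is the $2\times2$ matrix with
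$$\xi_\lambda(P)\equiv(b_1,b_2)\,\xi\lambda\pmod P.$$
Put $c=\det\xi$. Up to constants, $c\det F=J(P)$ and $D=\Delta/c^2$. Let $Z$ be the variety of triples $(\xi,y,x)$ with $c\ne0$. Let $U_0\cong\mathbb G_a^2$ be the subgroup of $G'$ that adds multiples of $P$ to $b_1$ and $b_2$. Then $Y\cap\{c\ne0\}$ is a trivial $U_0$-torsor over $Z\cap\{D\ne0\}$. Write $n$ for a coordinate on $U_0$. Up to constants, $dy\,dx=J\,dP$ and $db_1\,db_2=J^2c^{-4}d\xi\,dn$, so
\begin{equation}\label{E:form}
dF/\det F=c^{-3}\,d\xi\,dy\,dx\,dn.
\end{equation}

\subsection{The double quotient}
Let $G$ be the split group $G_2$. Grade its $7$-dimensional representation as $V_+\oplus V_0\oplus V_-$, with dimensions $2,3,2$. Let $LN$ be the Heisenberg parabolic stabilizing $V_+$, and let $N^-$ be opposite to $N$. Identify $V_+$ with $\m$, so that $L=\GL(\m)$. We have $N=\Sym^3\m\times\mathbb G_a$, with
$$(f,\zeta)(f',\zeta')=(f+f',\,\zeta+\zeta'+\omega(f,f')),\qquad\omega(f,f')=f_0f_3'-3f_1f_2'+3f_2f_1'-f_3f_0'.$$
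Here the cube of $(r,s)$ has coordinates $(r^3,r^2s,rs^2,s^3)$. The group $L$ acts on $f$ by $\Sym^3\otimes\det^{-1}$ and on $\zeta$ by $\det$. The elements $(\alpha\lambda^3,0)$ are long root elements. We regard scalars $t$ as central elements of $L$.

Let $\Pi\subset\Sym^3\m$ be the kernel of the linear map with $\lambda^3\mapsto y(\lambda)$. Thus $\Pi=\{(h_0,h_1,0,-h_0/2)\}$. This plane is Lagrangian and contains no nonzero cube. Its stabilizer in $\PGL(\m)$ is finite, because it permutes the four vertices, which are the ramification points of $y:\mathbb P(\m)\to\mathbb P^1$. Let $H=\{(h,0):h\in\Pi\}\subset N$. The formulas
$$y=(f_0/2+f_3,\ f_2),\qquad x=\zeta+f_0y_1-3f_1y_2$$
give an isomorphism $N/H\cong V/W$. It is the unique graded isomorphism that takes $(\lambda^3,0)H$ to the class of $\lambda$ for all $\lambda\in\m$, since no nonzero invariant of degree at most $6$ vanishes on $\m$. So it is defined over $k$, and it has this form in all Hesse coordinates, up to constants. Substitution shows that the class of a general vector $P$ corresponds to
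\begin{equation}\label{E:foot}
(P_0^3,0)\cdot\Big((0,0,-r\delta^2,3s\delta^2),\ -18r^3s\delta^2+2\delta^2(3s^2+\delta^2)^2\Big)H.
\end{equation}

To $w=(\xi,y,x)\in Z$ we attach $g(w)=\xi\cdot n\in G/H$, where $nH$ corresponds to $(y/c,x/c^2)$. We write $g(F)=g(w(F))$. This identifies $Z$ with $N^-\backslash N^-LN/H$, and $g(t\cdot F)=g(F)t$. The Haar form on the big cell $N^-LN$ is $dn^-\cdot c^3(d\xi/c^2)\cdot dn$. So the quotient form on $Z$ is $c^{-3}d\xi\,dy\,dx$, as in \eqref{E:form}.

\subsection{Extension across the mirrors}
Extend $\xi$ to $G$ as the block of $g$ that maps $V_+$ to $V_+$. The four double cosets of $LN^-$ and $LN$ have codimensions $0,1,3,5$, and $\xi$ has ranks $2,1,0,0$ on them. Let $G^1=\{\xi\ne0\}$.

For a basis $e_1,e_2$ of $\m$, the locus $\xi_{11}\ne0$ is the big cell of the other maximal parabolic. Its Levi factor contains the $\SL_2$ of the root vector $e_2^3$. Put $\lambda=e_2-(\xi_{12}/\xi_{11})e_1$, so that $\xi\lambda$ is divisible by $c$. Take the triangular decomposition of a matrix in this $\SL_2$ with top row $(c,\alpha)$. It shows that, modulo $N^-$, the locus has coordinates $(\xi,\alpha,n')$ with $(c,\alpha)\ne(0,0)$, such that for $c\ne0$ the point is
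\begin{equation}\label{E:chart}
\xi\cdot(\alpha\lambda^3/c,\,0)\cdot n'.
\end{equation}
Here $n'=(f',\zeta')\in N$, and $f'$ has no $e_2^3$ term.

Right multiplication by $h\in\Pi$ changes $\alpha$ by a multiple of $c$, and translates $f'$ by the class of $h$ modulo $\lambda^3$. As $\Pi$ contains no cube, this action is free and has Zariski local slices. So $G^1$ is an $N^-\times H$-torsor over a smooth variety $Z^1$. This variety is the union of $Z$ and an irreducible divisor $c=0$.

\begin{lemma}\label{L:pi}
The function $D$ is regular on $G$ and does not vanish identically on $c=0$. There is a $U_0$-equivariant rational map $\pi:G\times U_0\dashrightarrow Y$, regular where $cD\ne0$, such that the frame of $\pi(g,n)$ is the class of $g$, and such that:
\begin{enumerate}
\item the invariants of each column of $\pi$ are regular functions on $G\times U_0$;
\item each vector field on $Y$ from the Lie algebra of $G''$ lifts along $\pi$ to a regular vector field on $G\times U_0$.
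\end{enumerate}
\end{lemma}

\begin{proof}
Work near a point of $\GL_3$ where $\delta=0$ and $P_0$ is not on a vertex. There $c$ is a unit multiple of $\delta$. So $\xi\ne0$, and we may assume $\xi_{11}\ne0$. By \eqref{E:ker}, $P_0=\rho\lambda+c\nu$ with $\rho$ a unit and $\nu$ regular. Since $\omega(\lambda^3,\lambda^2\nu)=0$, the element $(P_0^3/c,0)$ is $(\rho^3\lambda^3/c,0)$ times a regular element of $N$. Comparing \eqref{E:foot} with \eqref{E:chart}, we see that $Y\dashrightarrow Z^1$ is regular at our point, with $\alpha\equiv\rho^3$ modulo $c$.

By \eqref{E:ker} again, the vectors
$$\xi_{e_1}(P),\qquad\big(\xi_\lambda(P)-\alpha R(\lambda)P\big)/c$$
are regular at our point. After the regular change of basis $(\xi e_1,\xi\lambda/c)^{-1}$, they give a rational section of $Y\dashrightarrow Z^1$ over a chart of $Z^1$. The resulting birational map from $Y$ to the product of the chart and $U_0$ is regular at our point. It is \'etale there by \eqref{E:form}, hence an open immersion. It follows that the sections for two charts differ by regular functions. So the products glue to a $U_0$-torsor $Y^1\to Z^1$.

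Outside codimension two, $Y^1$ is the union of an open subset of $Y$ and the divisor $D=0$. To study this divisor, make the substitution \eqref{E:D1} with $F'$ and $D_1$ as variables. By equivariance under $\iota$, the coordinates of $Y^1$ are regular in $(F',D_1)$ where $c\ne0$. The divisor $D_1=0$ dominates $D=0$. The functions in (1) are regular in $(F',D_1)$, and the action of $G''$ is covered by $F'\mapsto F'g$ for $g\in\GL_3$. So $D$, the functions in (1) and the vector fields in (2) are regular on $Y^1$.

Finally, $H^1(G^1,\O)=0$, because $G$ is smooth and affine and $G\setminus G^1$ has codimension $3$. So the pullback of $Y^1$ to $G^1$ is trivial. This gives $\pi:G^1\times U_0\to Y^1$, which is a torsor under $N^-\times H$. Its vertical tangent bundle is trivial, so the same vanishing lets us lift vector fields. Functions and vector fields extend across codimension $3$.
\end{proof}

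\section{Local results}\label{S:loc}

In this section, we compare the integral points of $Y$ and $G$ in both directions. Let $\K=\prod_v\K_v$, where $\K_v\subset Y(k_v)$ is compact and is the set of minimal points for $v\notin S$. For $g\in G(k_v)$, let $\|g\|$ be the largest absolute value of an entry of $g$ or $g^{-1}$. For adelic $g$, take the product over $v$.

\begin{lemma}\label{L:cover}
There are compact neighborhoods $\Omega_v$ of $1$ in $G(k_v)$, equal to $G(\O_v)$ for $v\notin S$, and countable sets $\mathcal D_v\subset G(k_v)$ containing $1$, with the following properties.
\begin{enumerate}
\item If $F\in\K_v$ and $c\ne0$, then $g(F)\in N^-(k_v)\,\Omega_v\,d\,H(k_v)$ for some $d\in\mathcal D_v$.
\item Put $\nu(d)=\vol\{u\in H(k_v):dud^{-1}\in\Omega_v\}$. For some $\varepsilon>0$ independent of $v$, the sum $\sum_{d\ne1}\|d\|^\varepsilon/\nu(d)$ is finite, and it is $O(q^{-3/2})$ for $v\notin S$.
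\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, when $v\notin S$, ``bounded'' means integral, and $\ll$ and $\asymp$ mean $\le$ and $=$. We use the following criterion. If
$$|\xi|\asymp|\lambda|\asymp\max(|\alpha|,|c|)\asymp1,\qquad|\xi\lambda|\ll|c|,$$
and $n'\in N$ is bounded, then \eqref{E:chart} lies in $N^-$ times a bounded set. Indeed, bounded changes of basis reduce this to $\xi=\diag(1,c)$ and $\lambda=e_2$, and then it is a statement in $\SL_2$.

Write $F$ as in \eqref{E:D1} with $F'$ and its inverse bounded. Here $D_1=1$, unless $v\notin S$ and $v(D)=1$. Put $\delta=\sqrt{D_1}\,\delta'$. We now choose Hesse coordinates, a representative of $F$, and $m\in k_v^\times$, and we put $c'=c/m^3$.

\emph{Case 1: $D_1=1$.} Take $\delta=0$ to be the mirror nearest to $P$. If $P$ is at distance $\gg1$ from the vertices, put $m=1$. Otherwise take the nearest vertex to be $(1,0,0)$, and choose $|m|\asymp\max(|s|,|\delta|)$. In both cases $|c'|\asymp|\delta'/m|$.

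\emph{Case 2: $v(D_1)=1$ and $P_0\not\equiv0$.} If the reduction of $P_0$ is not on a vertex, put $m=1$. Otherwise take that vertex to be $(1,0,0)$, and put $m=\gcd(s,\delta')$. Then $|c'|=|\delta'/m|$, except in the vertex case with $|s|<|m|$, where $|c'|=|\varpi|$.

In both cases we have
$$|\delta^2|,\ |s\delta'|\ll|c'm^2|,\qquad|s\delta^2|,\ |\delta^6|\ll|c'^2m^3|.$$
Put $d=\diag(m^2,m)\in L$, $\xi'=\xi d^{-1}$ and $\lambda=(r,s/m)$. Conjugation by $d$ sends $(f,\zeta)$ to $((m^3f_0,m^2f_1,mf_2,f_3),m^3\zeta)$. So \eqref{E:foot} gives
$$g(F)=\xi'\cdot(\lambda^3/c',0)\cdot n'\cdot d\,H,$$
with $n'$ bounded over $\bar k_v$. By \eqref{E:ker}, $|\xi'\lambda|\ll|c'|$. We also have $|\xi'|\asymp1$. Near a vertex this follows from \eqref{E:vert} and the last estimate. Elsewhere it holds because $c$ vanishes to order at most one.

We check rationality over $k_v$. When a vertex is used, it is the unique nearest one, so its $W$-orbit is Galois stable and $d$ is rational. If $|c'|$ is small, then the chosen mirror is the unique nearest one, or is the one fixed by inertia. The cocycle of $F$ then takes values in $\langle\iota\rangle\times\mu_3$, so $P_0^3$ is rational. If $|c'|\asymp1$, we absorb the cube into $n'$. In either case the class of $n'$ in $N/dHd^{-1}$ is rational. A linear complement to $d\Pi$, chosen with uniformly bounded projections, gives it a bounded rational representative. The criterion now gives (1). Since $d\cdot(h_0,h_1,0,-h_0/2)=(m^3h_0,m^2h_1,0,-h_0/2)$, we have $\nu(d)\asymp|m|^{-2}$. We need at most four elements $d$ for each value of $|m|$, taken from a geometric progression.

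\emph{Case 3: $v(D_1)=1$ and $P_0\equiv0$.} Now $\delta'$ is a unit. The formulas of Section~\ref{S:G2} give $v(c)=4$, $\varpi^2\mid\xi$, $\varpi^2\mid y$ and $\varpi^3\mid x$. So (1) holds with $d=(0,j/\varpi)\cdot\varpi^2$, for one of $q$ values of $j$, and $\nu(d)=q^4$.

In all cases $\|d\|$ is at most a fixed power of $\nu(d)$, up to a constant. This gives (2).
\end{proof}

For $v\notin S$, let $\mu_v(j)$ be the volume of the set of $g\in G(\O_v)$ with $v(D)=j$.

\begin{lemma}\label{L:dens}
Let $v\notin S$.
\begin{enumerate}
\item If $g\in G(\O_v)$ has $c\ne0$ and $v(D)\le1$, then $g\in G^1(\O_v)$, and $\pi(g,n)$ is minimal for all $n\in U_0(\O_v)$.
\item We have $\sum_{j\ge2}\mu_v(j)\ll q^{-2}$ and $\sum_{j\ge3}\mu_v(j)\ll q^{-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The left $N^-$-invariant functions on $G$ are generated by the entries of the two rows indexed by $V_+$. This is because the matrix coefficients for the two fundamental weights are these entries and their $2\times2$ minors. Under $g\mapsto gt$, the entries of $\xi$ have weight $1$ and the others have weight $0$ or $-1$. As $D$ has weight $2$, it lies in the square of the ideal generated by the entries of $\xi$. This proves the first claim of (1). The second follows from Lemma~\ref{L:pi}(1), since a vector with integral invariants is integral.

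For (2), the divisor $D=0$ on $G$ is reduced. We claim that its points of multiplicity at least $3$ have codimension at least $3$ in $G$. We may check this on $Z^1$. Where $c\ne0$, it holds because the cubic $\Delta$ has a triple root only at $y=0$, $x=0$. In the chart \eqref{E:chart}, $\partial D/\partial\zeta'$ is a constant times $\partial\Delta/\partial x$. On $\m$, the latter is a constant times $s^3(r^3-s^3)^3$. So on $c=0$, the divisor is smooth away from the four irreducible loci where $\lambda$ lies on a vertex. For almost all places splitting the vertices, Case 2 above with $(r,s,\delta')=(1,0,1)$ gives an integral point reducing to any one of these loci with $v(D)=1$. So $D$ has multiplicity at most one at their generic points. This proves the claim.

Now count residue discs. Smooth points of $D=0$ contribute $O(q^{-j})$ to the volume of $v(D)\ge j$. Singular points have total volume $O(q^{-2})$. On a disc of multiplicity $2$, the condition $v(D)\ge3$ asks for a nonzero quadratic polynomial to vanish modulo $\varpi$, which has probability $O(q^{-1})$. The remaining discs have total volume $O(q^{-3})$.
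\end{proof}

Let $\varrho_v$ be the density, on $Y(k_v)\cap\{c\ne0\}$, of the pushforward under $\pi$ of Haar measure on $G(\O_v)\times U_0(\O_v)$. It is locally constant, since $\pi$ is a submersion there. Let $\bar\varrho_v$ be its average under $G''(\O_v)$.

\begin{lemma}\label{L:avg}
For $v\notin S$, we have $\varrho_v\ll\bar\varrho_v$, with a constant independent of $v$.
\end{lemma}

\begin{proof}
Put $\mathcal G=G\times U_0$. Exponentiating the vector fields of Lemma~\ref{L:pi}(2) gives a formal map $(g,\gamma)\mapsto g'\in\mathcal G$ along $\mathcal G\times\{1\}\subset\mathcal G\times G''$. It satisfies $g'=g$ at $\gamma=1$, and
$$\pi(g')=\pi(g)\cdot\gamma.$$
After embedding $Y$ in a representation of $G''$ and clearing denominators, this is a system of polynomial equations.

Artin's theorem \cite[Theorem 1.10]{Art} approximates a formal solution, to any order, by a solution in the henselization. Apply it at any scheme point of $\mathcal G\times\{1\}$. We get an \'etale neighborhood $\mathcal U\to\mathcal G\times G''$, with trivial residue field extension at that point, and a solution $g'$ on $\mathcal U$ for which $(g',\gamma):\mathcal U\to\mathcal G\times G''$ is also \'etale. By noetherian induction, we may take $\mathcal U$ to be a finite disjoint union of these that has sections over the strata of a stratification of $\mathcal G\times\{1\}$.

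Spread this out over $\O_S$. For each $\bar g\in\mathcal G(\F_q)$, the fiber of $\mathcal U$ over $\bar g$ is smooth of dimension $9$ and has a rational point. By the Lang--Weil estimate, it has $\gg q^9$ rational points. Both \'etale maps preserve measure on residue discs and have bounded fibers. So for any measurable $\psi\ge0$ on $Y(k_v)$,
$$\int_{\mathcal G(\O_v)}\psi(\pi(g))\ll\int_{\mathcal U(\O_v)}\psi(\pi(g))\ll\int_{\mathcal G(\O_v)\times G''(\O_v)}\psi(\pi(g')\cdot\gamma^{-1}).$$
This is the asserted inequality almost everywhere. Both sides are locally constant.
\end{proof}

\section{Results on unipotent orbits}\label{S:dyn}

In this section, we prove equidistribution for the orbits of $H$, and bound the number of rational points that one point of $[G]$ can account for. For $h\in[G]$, put $\hgt(h)=\min_{\gamma\in G(k)}\|\gamma h\|$. Let $\sigma_t$ be the image of the probability measure on $[H]$ under $u\mapsto ut^{-1}$. We use two known results.

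The first is \cite[Theorem 5.2]{KM}. Let $h$ be a polynomial map of bounded degree from a fixed box to $\SL_n(\R)$. Suppose that $\sup_u\|h(u)w\|\gg1$ for all nonzero $w\in\wedge^j\Z^n$ and all $j$. Then the set of $u$ for which $h(u)\Z^n$ has a nonzero vector shorter than $\eta$ has measure $O(\eta^\kappa)$, for some $\kappa>0$.

The second is \cite[Theorem 1.7]{EMS}, which rests on Ratner's measure classification. Let $\Lambda$ be an arithmetic lattice in a connected real algebraic group $\mathbf G$ defined over $\Q$, and let $\mathbf H$ be a unipotent $\Q$-subgroup. Suppose that the translates by $g_i$ of the probability measure on $\mathbf H\Lambda/\Lambda$ converge to a probability measure. Then the limit is a translate of the invariant measure on $\mathbf L\Lambda/\Lambda$ for a connected $\Q$-subgroup $\mathbf L$. Moreover there are $\gamma_i\in\Lambda$ and bounded $c_i$ with $\gamma_i\mathbf H\gamma_i^{-1}\subset\mathbf L$ and $g_i\mathbf H=c_i\gamma_i\mathbf H$ for large $i$.

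\begin{proposition}\label{P:eq}
As $t\to\infty$, the measures $\sigma_t$ converge to Haar measure on $[G]$. There are $C,\kappa>0$ such that, for all $t,T>0$,
$$\sigma_t\{\hgt>T\}\ll\big(\max(1,t^{-1})^C/T\big)^\kappa.$$
\end{proposition}

\begin{proof}
Grade the complex Lie algebra $\mathfrak g$, and its representations, by the center of $L$. A general $h\in\Pi$ has distinct roots, so it lies in the open $L$-orbit in $\mathfrak g_1$. As $\dim\mathfrak g_0=\dim\mathfrak g_1$, it belongs to an $\mathfrak{sl}_2$-triple whose neutral element is twice the grading element. So in any representation, $H$-fixed vectors have nonnegative weights, and an $H$-fixed vector of weight zero is fixed by all of these triples.

We claim that the triples generate $\mathfrak g$. Let $\mathfrak l$ be the graded subalgebra they generate. Then $\mathfrak l_1\supset\Pi$, and $\dim\mathfrak l_0\ge\dim\mathfrak l_1=\dim\mathfrak l_{-1}$ by $\mathfrak{sl}_2$-theory. If $\mathfrak l_1=\Pi$, then $\mathfrak l_0$ consists of scalars, which is impossible. If $\dim\mathfrak l_1=3$, then $\mathfrak l_0$ is a Borel subalgebra and $\mathfrak l_1=(\lambda^3)^\perp$ for some $\lambda$. This forces $\lambda^3\in\Pi^\perp=\Pi$, which is also impossible. So $\mathfrak l$ contains $\mathfrak g_{\pm1}$, and the claim follows. Applying this to each complex factor, we get the same conclusions for $\mathbf H=H(k_\infty)$ in $\mathbf G=G(k_\infty)$.

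By strong approximation, it suffices to work on $\mathbf G/\Lambda$ for congruence subgroups $\Lambda$. We pass to this quotient by inversion, so that we translate by $t$ on the left.

The span of the $\mathbf H$-orbit of a nonzero vector $w$ contains a nonzero fixed vector. So the projection of $uw$ to the nonnegative weight spaces is not identically zero in $u$. By compactness, $\sup_u\|tuw\|\gg\|w\|$ for $t\ge1$, with $u$ in a fixed box. Now apply the first result to the adjoint representation. By reduction theory, $\hgt$ is bounded by a negative power of the shortest vector, so the estimate follows for $t\ge1$. The case $t<1$ follows from the case $t=1$.

In particular, every limit of the $\sigma_t$ is a probability measure, and the second result applies. Let $w$ be a rational vector spanning the top exterior power of the Lie algebra of $\mathbf L$. The vectors $w_i=\gamma_i^{-1}w$ are $\mathbf H$-fixed and lie in a fixed lattice, and $t_iw_i=c_iw$ is bounded. The weight decomposition is rational, so $w_i$ has weight zero for large $i$. Then $w_i$ is fixed by $\mathbf G$. So $\mathbf L$ is a normal subgroup containing $\mathbf H$, and $\mathbf L=\mathbf G$.
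\end{proof}

For a function $\Phi$ on $G$ over $k_v$ or $\A$, put $\Phi^\flat(w)=\int_{N^-}\int_H\Phi(n^-g(w)u)\,du\,dn^-$. Scalars act on frames by $t\cdot(\xi,y,x)=(t\xi,ty,t^2x)$.

\begin{corollary}\label{C:count}
Let $\Phi\ge0$ be in $C_c(G(\A))$. Then
$$\limsup_{t\to\infty}\ t^{-2}\sum_{w\in Z(k)}\Phi^\flat(t^{-1}w)\le\int_{G(\A)}\Phi.$$
If $\Phi$ is supported in the big cell at some place, then the limit exists and equality holds.
\end{corollary}

\begin{proof}
Conjugation by $t$ multiplies the measure on $H(\A)$ by $t^2$. Unfolding therefore gives
$$t^{-2}\sum_w\Phi^\flat(t^{-1}w)=\int_{[H]}\int_{[N^-]}\ \sum_{\gamma\in(N^-LN)(k)}\Phi(n^{-1}\gamma ut^{-1})\,dn\,du.$$
If we sum over all of $G(k)$ instead, the inner integral is a continuous function of $ut^{-1}$ with compact support on $[G]$. Now use Proposition~\ref{P:eq} and the fact that $G$ has Tamagawa number $1$.
\end{proof}

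The next lemma holds for any split semisimple group $G$, with a maximal unipotent subgroup $U$ normalized by the split torus. Let $l$ be an element of the torus with coordinates in $\R_{>0}$, and let $\Omega\subset G(\A)$ be compact. Put
$$\mathcal E_l(h)=\#\{\gamma\in U(k)\backslash G(k):\gamma h\in U(\A)\,l\,\Omega\}.$$

\begin{lemma}\label{L:mult}
With products taken over the roots $\beta$ of $U$, we have
$$\mathcal E_l(h)\ll\prod_\beta\max(1,\beta(l)^{-1})\qquad\text{and}\qquad\mathcal E_l(h)\ll\hgt(h)^C\prod_\beta\beta(l)^{-1}.$$
\end{lemma}

\begin{proof}
Let $B$ be a small neighborhood of $1$ in $G(\A)$, and let $B_U\subset U(\A)$ be a compact neighborhood of $1$ that surjects onto $[U]$. For each coset counted, the set of $u\in U(\A)$ with $u\gamma h\in B_U\,lB\Omega$ has measure $\gg\prod_\beta\max(1,\beta(l))$. On the other hand, for fixed $u$, the number of $\gamma\in G(k)$ with this property is
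$$\ll\vol(B\,B_U\,lB\Omega)\ll\prod_\beta\max(1,\beta(l))\max(1,\beta(l)^{-1}).$$
This holds because the left translates of $B$ by distinct rational points are disjoint. Integrating over $[U]$ gives the first bound.

For the second, take a representative with $\|h\|=\hgt(h)$. Each coset counted satisfies $\gamma b\in U(\A)\,l\,\Omega h^{-1}B$ for all $b\in B$. Integrating over $b$ bounds $\mathcal E_l(h)$ by a constant times the volume of $U(k)\backslash U(\A)\,l\,\Omega h^{-1}B$. This volume is $\ll\|h\|^C\prod_\beta\beta(l)^{-1}$.
\end{proof}

\section{Upper bounds}\label{S:up}

In this section, we show that few orbits lie in the cusp of $[G']$, and that few frames have $D$ divisible by the square of a large prime. We call a point of $Y(k)$, or its orbit or frame, nondegenerate if its class is.

\begin{proposition}\label{P:cusp}
For $t\ge1$, there are $O(t^2)$ nondegenerate $G'(k)$-orbits containing a point $F$ such that $F\cdot g\in t\cdot\K$ for some $g\in G'(\A)$. For each $\eta>0$, there is a compact subset of $[G']$ such that at most $\eta t^2$ of these orbits admit such a $g$ outside it.
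\end{proposition}

\begin{proof}
Use reduction theory, and enlarge $S$ and $\K$ to absorb a compact set. We may then assume
$$F\cdot n\cdot\diag(a_1^{-1},a_2^{-1},a_3^{-1})=t\cdot F',\qquad F'\in\K.$$
Here $n$ is upper unipotent, and the $a_i$ are powers of $2$ with $a_1\ll a_2\ll a_3$ and $a_1a_2a_3=1$. By Lemma~\ref{L:orb}, $c\ne0$. Let $n_2$ be the lower right $2\times2$ block of $n$. From the definition of the frame,
$$\xi(F)=ta_1^4\,n_2\diag(a_2^{-1},a_3^{-1})\,\xi(F'),\qquad y(F)=ta_1^3y(F'),\qquad x(F)=t^2a_1^6x(F').$$
Hence
$$g(F)=n_2\,l\,g(F')\,t',\qquad l=\diag(a_3/a_1,\,a_2/a_1),\qquad t'=ta_1^6.$$
Put $b=a_1/a_2\ll1$. The second row of $\xi(F)$ is a nonzero vector in $k^2$, and it equals $t'/b$ times a bounded adelic vector. So $t'\gg b$ by the product formula.

Let $U\subset G$ be generated by $N^-$ and the upper unipotent subgroup of $L$. By Lemma~\ref{L:cover}, $g(F)\in U(\A)\,l\,\Omega\,d\,t'H(\A)$, where $\Omega=\prod\Omega_v$ and $d=(d_v)$. Write $\nu(d)=\prod\nu(d_v)$. Then $g(F)ut'^{-1}d^{-1}\in U(\A)\,l\,\Omega^2$ for a set of $u\in H(\A)$ of measure at least $t'^{-2}\nu(d)$.

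The double coset $U(k)g(F)H(k)$ determines $y$, $x$ and $c$, and hence the orbit of $F$. So the number of orbits with given $a_i$ and $d$ is at most
\begin{equation}\label{E:unf}
\frac{t'^2}{\nu(d)}\int_{[H]}\mathcal E_l(ut'^{-1}d^{-1})\,du,
\end{equation}
where $\mathcal E_l$ is formed with $\Omega^2$. The six numbers $\beta(l)^{-1}$ are
$$a_3^3,\qquad a_3/a_1,\qquad a_2/a_1,\qquad a_2^3,\qquad a_1^{-3},\qquad a_2/a_3.$$
The first five have product $a_1^{-9}$. Among those five, only $a_2^3$ can be small. Lemma~\ref{L:mult} therefore gives
$$\mathcal E_l\ll a_1^{-9}\max(1,a_2^{-3})\qquad\text{and}\qquad\mathcal E_l\ll a_1^{-9}\hgt^C.$$

Use the second bound where $\hgt\le T$ and the first elsewhere, for some $T\gg1$. By Proposition~\ref{P:eq}, \eqref{E:unf} is
$$\ll\frac{t^2}{\nu(d)}\Big(a_1^3T^C+b^3\min\big(1,(\|d\|\,b^{-C}/T)^\kappa\big)\Big).$$
Take $T=a_1^{-1/C}$. For small $\varepsilon>0$, the bound is $\ll t^2a_1^{\varepsilon/C}\|d\|^\varepsilon/\nu(d)$. The sum over $d$ converges by Lemma~\ref{L:cover}(2). For each $a_1$ there are $O(1+|\log a_1|)$ choices of $a_2$. Summing over $a_1$ proves both statements.
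\end{proof}

Let $H^1_S(M_\chi)$ be the group of classes in $H^1(k,M_\chi)$ that are unramified outside $S$.

\begin{corollary}\label{C:bdd}
We have $\sum_{\mathfrak f(\chi)\le X}|H^1_S(M_\chi)|\ll X$.
\end{corollary}

\begin{proof}
The classes that are trivial at all $v\in S$ form a subgroup of bounded index, and they are isotropic. A character with $\mathfrak f(\chi)\asymp t^2$ is given by a squarefree $D\in\O_S$ lying in $t^2$ times a fixed compact subset of $k_S^\times$. So Proposition~\ref{P:cusp}, summed dyadically, bounds the nondegenerate classes in this subgroup. A nonzero degenerate class comes from one of at most four submodules of order $3$. It gives a cubic extension of $k$ whose discriminant has norm $O(\mathfrak f(\chi))$, in a bounded-to-one way. There are $O(X)$ such extensions by \cite{DW}.
\end{proof}

From now on, $\phi=\phi_S\otimes\bigotimes_{v\notin S}1_{\min}$, where $\phi_S\ge0$ is in $C_c(Y(k_S))$. For a frame $w=w(F)$ with $c\neq0$, put $\phi^\flat(w)=\int_{U_0}\phi(F\cdot n)\,dn$. This function is bounded. For $v\notin S$, its local factor is the indicator function of the frames of minimal points.

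Let $\Phi_v$ be the indicator function of $G(\O_v)$. Then $\Phi_v^\flat$ is the integral of $\varrho_v$ over $U_0$. It equals $1$ on the image of $G^1(\O_v)$, because $G^1\to Z^1$ is a torsor. Since $\varrho_v$ is $U_0(\O_v)$-invariant, Lemma~\ref{L:dens}(1) gives
\begin{equation}\label{E:good}
\varrho_v\le1_{\min}\qquad\text{where }v(D)\le1.
\end{equation}

\begin{proposition}\label{P:sieve}
Let $S'\supset S$ be finite, and put $\Psi=\phi_{S'}^\flat\otimes\bigotimes_{v\notin S'}\Phi_v^\flat$. The sum of $\Psi(t^{-1}w)$, over those $w\in Z(k)$ with $v(D)\ge2$ for some $v\notin S'$, is
$$\ll t^2\sum_{v\notin S'}q_v^{-2}.$$
The implied constant is independent of $S'$.
\end{proposition}

\begin{proof}
The sum equals the integral over $n\in[U_0]$ of the corresponding sum of $\phi_{S'}\otimes\bigotimes_{v\notin S'}\varrho_v$ at the points $t^{-1}F\cdot n$, for $F\in Y(k)$ with $c\ne0$. By \eqref{E:good} and Lemma~\ref{L:avg}, we may replace the factor at each $v\notin S$ by
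$$1_{\min}+C\,1_{v(D)\ge2}\,\bar\varrho_v,$$
which is $G'(\O_v)$-invariant. After enlarging $\phi_S$ by a fixed amount, we may bound the integral over $[U_0]$ by a constant times the integral over $[G']$. This unfolds to a sum over pairs $(D,z)$ of products of orbital integrals.

The orbital integrals are bounded at $v\in S$. They are at most $1$ where $v\notin S$ and $v(D)\le1$, and there they vanish unless $z$ is unramified. Where $v(D)=j\ge2$, they are $\ll q^j\mu_v(j)$. This follows from \eqref{E:int}, since $\bar\varrho_v$ is invariant under scaling by units and the set $D\,\O_v^{\times2}$ has measure $\gg q^{-j}$.

Write $D=m^2D_0$, with $D_0\in\O_S$ squarefree, and fix the ideal $(m)$ of $\O_S$. The character $\chi$ of $D$ has $\mathfrak f(\chi)\ll t^2/N(m)^2$, and each character arises from $O(1)$ values of $D$. Allowing $z$ to ramify at a prime dividing $m$ multiplies the number of classes by at most $81$. By Corollary~\ref{C:bdd}, the total is
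$$\ll t^2\sum_{(m)}\ \prod_{v:\ v(m)=i\ge1}C'\big(\mu_v(2i)+q\,\mu_v(2i+1)\big),$$
where $(m)$ must have a prime factor outside $S'$. By Lemma~\ref{L:dens}(2), the sum of the local factors over $i\ge1$ is $O(q^{-2})$.
\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:main}

In this section, we first count frames and then pass to orbits. A prime on a sum restricts it to nondegenerate points. We write $\int\phi$ for the product of the local integrals, which converges.

\begin{proposition}\label{P:frames}
As $t\to\infty$, we have $t^{-2}\sum'_{w\in Z(k)}\phi^\flat(t^{-1}w)\to\int\phi$.
\end{proposition}

\begin{proof}
Let $S'\supset S$ be finite. Any continuous function $\psi\ge0$ on $Z(k_{S'})$ with compact support has the form $\Phi_{S'}^\flat$, with $\Phi_{S'}\ge0$ supported in the big cell. By Corollary~\ref{C:count},
\begin{equation}\label{E:asym}
t^{-2}\sum_w\Big(\psi\otimes\bigotimes_{v\notin S'}\Phi_v^\flat\Big)(t^{-1}w)\longrightarrow\int\psi\cdot\prod_{v\notin S'}\vol G(\O_v).
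\end{equation}
By \eqref{E:form}, $\int\phi_{S'}^\flat=\int\phi_{S'}$. The products over $v\notin S'$ of $\vol G(\O_v)$ and of $\int1_{\min}$ both tend to $1$ as $S'$ grows.

\emph{Upper bound.} Choose $\K$ to contain the support of $\phi$, and assign to each frame in the sum an element $d$ as in Lemma~\ref{L:cover}. The argument for \eqref{E:unf}, with $l=1$ and $N^-$ in place of $U$, shows that $O(t^2/\nu(d))$ frames have a given $d$. So the frames with $d_v\ne1$ for some $v\notin S'$ contribute $O(t^2\sum_{v\notin S'}q_v^{-3/2})$.

Next consider the frames with $|c(t^{-1}w)|_v\le\eta$ for some $v\in S'$. Those with $d$ outside a large finite set contribute little, by the same bound. For each remaining $d$, apply Corollary~\ref{C:count} to a function supported near $\Omega^2d\cap\{|c|_v\le\eta\}$. The volume of this set tends to $0$ with $\eta$, so these frames are negligible as $\eta\to0$.

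For all other frames, $t^{-1}w$ lies in a fixed compact subset of $Z(k_{S'})$, and $\Phi_v^\flat\ge1$ for $v\notin S'$. So \eqref{E:asym} bounds their contribution. Let $\eta\to0$ and then let $S'$ grow. The upper limit is at most $\int\phi$.

\emph{Lower bound.} Consider the places $v\in S'\setminus S$ at which Galois acts trivially on $M$. When $D$ is a unit square at $v$, an unramified local class is an element of $M$, defined up to sign. If these elements span $M$, then the global class is nondegenerate. By \eqref{E:int}, the proportion of $\int\phi_{S'}$ on which they fail to span tends to $0$ as $S'$ grows.

Choose $\psi\le\phi^\flat_{S'}$ with compact support on which they span, and with integral close to $\int\phi_{S'}$. In \eqref{E:asym}, discard the frames with $v(D)\ge2$ for some $v\notin S'$. By Proposition~\ref{P:sieve}, the loss tends to $0$ as $S'$ grows. Each remaining frame is nondegenerate, and by \eqref{E:good} it is counted with weight at most $\phi^\flat(t^{-1}w)$. So the lower limit is at least $\int\phi$.
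\end{proof}

For $g\in[G']$, put
$$f_t(g)=t^{-2}\sideset{}{'}\sum_{F\in Y(k)}\phi(t^{-1}F\cdot g).$$

\begin{proposition}\label{P:total}
As $t\to\infty$, we have $\int_{[G']}f_t\to3\int\phi$.
\end{proposition}

\begin{proof}
The set of $g\in G'(\A)$ for which $\K\cdot g$ meets $\K$ is compact. So each orbit has bounded adelic orbital integral, and contributes a bounded amount to $t^2f_t$ on a compact set. By Proposition~\ref{P:cusp}, the $f_t$ are uniformly bounded on compact sets and have bounded integrals, and no mass escapes to infinity. Let $f\in L^1([G'])$ be a locally weak limit of a subsequence. It suffices to show that $\int f=3\int\phi$.

Apply Proposition~\ref{P:frames} to the translates of $\phi$, enlarging $S$ as needed. It gives $\int_{[U_0]}f_t(ng)\,dn\to\int\phi$ for every $g$. The same then holds for the full upper unipotent group $U'$ in place of $U_0$. Let $\psi\ge0$ be continuous with compact support on $U'(\A)\backslash G'(\A)$, and put $\mathcal E(g)=\sum_{\gamma\in U'(k)\backslash G'(k)}\psi(\gamma g)$. Unfolding gives
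\begin{equation}\label{E:eis}
\int_{[G']}f\,\mathcal E=\int\phi\cdot\int_{[G']}\mathcal E.
\end{equation}

Average a nonzero $\psi$ over a fundamental domain for the norm one part of the adelic diagonal torus. Then $\mathcal E$ is orthogonal to the nontrivial characters of $[G']$. Now translate $\psi$ on the left by diagonal elements $l$ with $\beta(l)\to0$ for all roots $\beta$ of $U'$, and normalize $\mathcal E$ to have mean $1$. These functions $\mathcal E$ are uniformly bounded, by the first bound in Lemma~\ref{L:mult}. They converge weakly to $1$, by the equidistribution of expanding horospheres, which follows from the Howe--Moore theorem. So \eqref{E:eis} gives $\int f=\vol[G']\int\phi$. The Tamagawa number of $\PGL_3$ is $3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We may assume that each $\mathcal L_v$ is a single class $z_v$. Let $\vartheta\ge0$ be in $C_c(k_S^\times)$ and supported on the square classes given by the $\chi_v$. The orbits of $G''(k_S)$ on $Y(k_S)$ are open and closed. So we can choose $\phi_S$ with $O_{\phi_S}(D,z)=\vartheta(D)$ when $z=(z_v)_{v\in S}$, and with all other orbital integrals zero.

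Let $\mathcal N(D)$ be the number of classes counted in the theorem for the character of $D$. These classes are locally isotropic everywhere, hence isotropic. We have $H^0(k,M_D)=0$ for all but finitely many characters. Unfold the integral in Proposition~\ref{P:total} using Lemma~\ref{L:orb}, and compute $\int\phi$ by \eqref{E:int}. The factors $\vol G'(\O_v)$ cancel, and we get
$$\sum_{D\in\O_S\text{ squarefree}}\vartheta(t^{-2}D)\,\mathcal N(D)\ \sim\ \frac{3}{\prod_{v\in S}|H^0(k_v,M_{\chi_v})|}\cdot t^2\int\vartheta\cdot\prod_{v\notin S}(1-q_v^{-2}).$$
The expression following the fraction is the asymptotic value of $\sum_D\vartheta(t^{-2}D)$, by the usual squarefree sieve.

Characters correspond to squarefree $D$ modulo $\O_S^{\times2}$, and $\mathfrak f(\chi)=\prod_{v\in S}|D|_v$. The group $\O_S^{\times2}$ is cocompact in the norm one subgroup of $k_S^\times$. So, on the given square classes, the sum of $\vartheta$ over this group can be any nonnegative function in $C_c(\R_{>0})$ of the norm. Approximating intervals and summing dyadically gives the theorem.
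\end{proof}

\section{Class groups and Selmer groups}\label{S:app}

In this section, we compute the local factors in Theorem~\ref{T:main} for each application. Each family is a finite union of families with fixed components $\chi_v$ for $v\in S$. On each of these, the stated ordering agrees with the ordering by $\mathfrak f(\chi)$, and we will see that the average does not depend on the $\chi_v$.

\begin{proof}[Proof of Theorem~\ref{T:sel}]
Take $M=E[3]$, and let $S$ contain the places of bad reduction. Let $\mathcal L_v$ be the image of the local Kummer map, which is isotropic. Outside $S$, this image is the unramified subgroup. At every place,
$$|E_\chi(k_v)/3E_\chi(k_v)|\,/\,|E_\chi(k_v)[3]|=|3|_v^{-1}.$$
By the product formula, the average number of nondegenerate Selmer classes is $3$. As $M$ is irreducible, the only other class is $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Q8}, and of Theorem~\ref{T:quad} when $\mu_3\subset k$]
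Let $M=\F_3^2$, with Galois acting through $\rho$ or trivially, respectively. Then $\wedge^2M\cong\mu_3$. As $|\Gamma|$ is prime to $3$, class field theory identifies the $\Gamma$-homomorphisms $\Cl_{K|k}\to M_\chi$ with the everywhere unramified classes in $H^1(k,M_\chi)$. Surjections correspond to nondegenerate classes.

At a finite place, including those above $3$, the unramified subgroup $\mathcal L_v$ has order $|H^0(k_v,M_\chi)|$. It is isotropic, because the residue field has cohomological dimension one. Each of the $u$ infinite places is complex and contributes $1/9$. So the average is $3/9^u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:quad} when $\mu_3\not\subset k$]
Take $M=\Z/3\oplus\mu_3$. Let $\mathcal L_v$ be the sum of the unramified subgroup of $H^1(k_v,\Z/3\otimes\chi)$ and its annihilator under local duality. This subgroup is isotropic. By the local Euler characteristic formula, $|\mathcal L_v|/|H^0(k_v,M_\chi)|=|3|_v^{-1}$, so the average in Theorem~\ref{T:main} is $3$.

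The Selmer group of the first summand has order $h=|\Cl_{K|k}[3]|$. By the Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW}, that of the second has order $3^uh$ for all but finitely many $\chi$. A class is nondegenerate exactly when both of its components are nonzero. So $(h-1)(3^uh-1)$ has average $3$. By \cite{DW}, $h-1$ has average $3^{-u}$. Therefore
$$(h-1)(h-3)=3^{-u}(h-1)(3^uh-1)-(3-3^{-u})(h-1)$$
has average $9^{-u}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Art} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).

\bibitem{BKLS} M. Bhargava, Z. Klagsbrun, R. J. Lemke Oliver and A. Shnidman, \emph{$3$-isogeny Selmer groups and ranks of abelian varieties in quadratic twist families over a number field}, Duke Math. J. 168 (2019).

\bibitem{BS} M. Bhargava and A. Shankar, \emph{Ternary cubic forms having bounded invariants, and the existence of a positive proportion of elliptic curves having rank $0$}, Ann. of Math. 181 (2015).

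\bibitem{CL} H. Cohen and H. W. Lenstra, Jr., \emph{Heuristics on class groups of number fields}, Lecture Notes in Math. 1068 (1984).

\bibitem{CM} H. Cohen and J. Martinet, \emph{\'Etude heuristique des groupes de classes des corps de nombres}, J. Reine Angew. Math. 404 (1990).

\bibitem{DW} B. Datskovsky and D. J. Wright, \emph{Density of discriminants of cubic extensions}, J. Reine Angew. Math. 386 (1988).

\bibitem{DH} H. Davenport and H. Heilbronn, \emph{On the density of discriminants of cubic fields II}, Proc. Roy. Soc. London Ser. A 322 (1971).

\bibitem{Ell} J. S. Ellenberg, \emph{Recent progress around Cohen--Lenstra heuristics}, S\'eminaire Bourbaki 1251, arXiv:2606.06024.

\bibitem{EMS} A. Eskin, S. Mozes and N. Shah, \emph{Unipotent flows and counting lattice points on homogeneous varieties}, Ann. of Math. 143 (1996).

\bibitem{GGS} W. T. Gan, B. Gross and G. Savin, \emph{Fourier coefficients of modular forms on $G_2$}, Duke Math. J. 115 (2002).

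\bibitem{JR} D. Jiang and S. Rallis, \emph{Fourier coefficients of Eisenstein series of the exceptional group of type $G_2$}, Pacific J. Math. 181 (1997).

\bibitem{KM} D. Kleinbock and G. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998).

\bibitem{LL} A. Landesman and I. Levy, \emph{Homological stability for Hurwitz spaces and applications}, arXiv:2503.03861.

\bibitem{Mal08} G. Malle, \emph{Cohen--Lenstra heuristic and roots of unity}, J. Number Theory 128 (2008).

\bibitem{Mal10} G. Malle, \emph{On the distribution of class groups of number fields}, Experiment. Math. 19 (2010).

\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem{ON} C. O'Neil, \emph{The period-index obstruction for elliptic curves}, J. Number Theory 95 (2002).

\bibitem{Pag} Pagano, preprint (2026), Theorem 1.1, as quoted in Remark 7.1 of arXiv:2612.43747.

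\bibitem{PR} B. Poonen and E. Rains, \emph{Random maximal isotropic subspaces and Selmer groups}, J. Amer. Math. Soc. 25 (2012).

\bibitem{SW} W. Sawin and M. M. Wood, \emph{Conjectures for distributions of class groups of extensions of number fields containing roots of unity}, arXiv preprint (2023).

\bibitem{SW2} W. Sawin and M. M. Wood, \emph{Distributions of unramified extensions of global fields}, arXiv:2602.21032.

\bibitem{Smi} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II}, arXiv:2207.05674 and arXiv:2207.05143.

\end{thebibliography}

\end{document}
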